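\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\eF}{e_{\F}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
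\newcommand{\id}[1]{\langle #1\rangle}

\title{Regularity for polynomials in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The algorithmic regularity lemma of Bhattacharyya, Hatami and Tulsiani refines a collection of low-degree polynomials into a pseudorandom one. Its running time is polynomial in the number of variables, but exponential in the size of the collection and in the rank that is demanded. We remove both exponentials. Over every prime field, we give a deterministic algorithm that either certifies that a collection is regular or finds a short decomposition of one of its linear combinations, in time polynomial in every parameter except the degree. In high characteristic we also find, in randomized polynomial time, a regular refinement that is as small as any polynomially more regular one.

As a consequence, a polynomial of bias $\delta$ can be written in terms of $\mathrm{polylog}(1/\delta)$ polynomials of lower degree, in polynomial time independent of $\delta$. We also decode Reed--Muller codes from polynomial noise. Over a fixed field of high characteristic, agreement $1/p+\varepsilon$ with an unknown codeword yields a codeword with agreement $1/p+\varepsilon^{O(1)}$ in deterministic time $\mathrm{poly}(n,1/\varepsilon)$. Under the Exponential Time Hypothesis a power of $1/\varepsilon$ is necessary here.
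\end{abstract}

\section{Introduction}

A regularity lemma breaks an arbitrary object into a few pieces that behave like random ones. To run its proof as an algorithm, one needs a procedure that either certifies the current pieces or shows how to split them. For graphs, Alon, Duke, Lefmann, R\"odl and Yuster \cite{ADLRY} found such a procedure. It runs in polynomial time, at the price of a polynomial gap between the regularity it certifies and the irregularity it exhibits. We give a procedure of this kind for polynomials on $\F^n$, where $\F=\F_p$.

Following Green and Tao \cite{GT}, let $\rank_{k-1}(P)$ be the least number of polynomials of degree less than $k$ that determine $P$. A list of polynomials, called a \emph{factor}, is regular if all its nonzero linear combinations have high rank. Green and Tao showed that every factor has a regular refinement of bounded size. Bhattacharyya, Hatami and Tulsiani \cite{BHT} made this algorithmic by replacing rank with analytic conditions that can be estimated by sampling. When $p$ exceeds the degree, their algorithm makes the Gowers norm of every nonzero linear combination small. Derandomizations and extensions to other fields appear in \cite{Bha,BB}.

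These algorithms are efficient when the parameters are constants. To check that $m$ polynomials have Gowers norms at most $p^{-s}$, which corresponds to rank about $s$, they go through all $p^m$ combinations and evaluate each at $p^{\Omega(s)}$ points. Our main theorem replaces this search by linear algebra.

Write $\eF(c)=e^{2\pi ic/p}$, $\bias(P)=|\E_x\eF(P(x))|$ and $\cor_k(P)=\max_{\deg Q<k}\bias(P-Q)$. A \emph{decomposition of length $r$} of a polynomial of degree at most $k$ is an identity
\[
P=Q_0+A_1B_1+\dots+A_rB_r,
\]
where $\deg Q_0<k$, the $A_j$ and $B_j$ are nonconstant, and $\deg A_j+\deg B_j=k$. It shows that $\rank_{k-1}(P)\le 2r+1$.

\begin{theorem}[Certifying regularity]\label{thm:test}
Fix $k\ge2$. There is a deterministic algorithm that, given a prime $p$, polynomials $P_1,\dots,P_m$ of degree at most $k$ on $\F_p^n$ and an integer $s\ge1$, runs in time $(n+m+s+\log p)^{O_k(1)}$ and does one of the following.
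\begin{enumerate}
\item[(i)] It reports, correctly, that $P_c=\sum_ic_iP_i$ satisfies $\cor_k(P_c)\le p^{-s}$ for every $c\ne0$. In this case $\rank_{k-1}(P_c)\ge s$, and if $k<p$ then also $\|\eF(P_c)\|_{U^k}\le p^{-s}$.
\item[(ii)] It returns some $c\neq0$ and a decomposition of $P_c$ of length $r\le(m+s)^{O_k(1)}$. If $k<p$ then $r=O_k(ms^{k-1}\log^{k^2}(2ms))$.
\end{enumerate}
\end{theorem}

Thus the original, rank-based notion of regularity can be handled efficiently in every characteristic. Let $F\ge1$ be a nondecreasing integer function, given by an oracle. A factor with $M$ members is \emph{$F$-regular} if its nonzero combinations have rank at least $F(M)$, and \emph{$F$-uniform} if they have Gowers norm at most $p^{-F(M)}$. Precise definitions are in Section~\ref{sec:defs}.

\begin{theorem}[Refinement]\label{thm:refine}
Fix $d$, and let $\cF$ be a given factor of $m$ polynomials of degree at most $d$.
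\begin{enumerate}
\item[(a)] For every prime $p$, an $F$-regular refinement of $\cF$ can be found deterministically in time $(n+m+\log p)^{O_d(1)}$. Its size is bounded in terms of $d$, $m$ and $F$, and it is $F$-uniform if $p>d$.
\item[(b)] Fix $p>d$. There are a constant $C=C(p,d)$ and a randomized algorithm, running in time $(n+m)^{O_{p,d}(1)}$, that always returns an $F$-uniform refinement of $\cF$. With probability at least $2/3$, it has no more members than the smallest $F^*$-regular refinement of degree at most $d$, where $F^*(x)=(x+F(x))^C$.
\end{enumerate}
Both algorithms write the members of $\cF$ as explicit polynomials in the new factor. Their running times do not depend on $F$.
\end{theorem}

The size bound in (a) is of Ackermann type, as in \cite{GT}, so on its own it allows an enormous output. Part (b) bounds the output by the optimum for the given input. For example, it recovers from $\Gamma(R_1,\dots,R_M)$ a representation with at most $M$ inner polynomials, provided that the hidden factor $(R_i)$ has degree at most $d$ and rank at least a fixed power of $M+1$. Here $M$ can be as large as $n^{\Omega(1)}$. A guarantee of this type for graph partitions is due to Fischer, Matsliah and Shapira \cite{FMS}.

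\paragraph{Biased polynomials and worst-case to average-case reductions.}
A polynomial of degree $d$ and bias $\delta$ has bounded rank. This was proved in \cite{GT} for $p>d$, and by Kaufman and Lovett \cite{KL} for all $p$. For $p>d$ the bound was improved to $\mathrm{polylog}(1/\delta)$ by Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil} and, after \cite{CM,MZ}, to $O(\log(1/\delta))$ by Chen and Ye \cite{CY}. These are existence theorems. The algorithm of \cite{BHT} starts from $\mathrm{poly}(1/\delta)$ derivatives and regularizes them, so the bounds on its output and its running time are of Ackermann type in $1/\delta$.

\begin{theorem}[Computing a biased polynomial]\label{thm:bias}
Fix $d\ge2$. Given any prime $p$ and any polynomial $P$ of degree $d$ on $\F_p^n$, one can find deterministically, in time $(n+\log p)^{O_d(1)}$, a decomposition of $P$ of length $(s+1)^{O_d(1)}$, where $s=1+\log_p(1/\cor_d(P))$. If $p>d$, the length is $O_d(s^{d-1}\log^{d^2}(2s))$.
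\end{theorem}

The running time does not depend on the bias. So the theorem gives a nontrivial decomposition even at bias $2^{-n^c}$, for a small $c=c(d)$, which sampling cannot detect in polynomial time.

\paragraph{Decoding Reed--Muller codes from structured noise.}
The main application in \cite{BHT} is to find a codeword of order $k$ near a received word that is itself a polynomial of degree $d<p$. There the running time and the loss in agreement both come from the regularity lemma. For arbitrary received words, time $\mathrm{poly}(n,1/\varepsilon)$ has been achieved for binary codes of order two \cite{ADGG}, and order three has been treated with weaker bounds \cite{KLT}. For polynomial noise we obtain polynomial bounds at every order.

\begin{theorem}[Decoding]\label{thm:decode}
Fix $p$ and $1\le k<d$, and let $0<\varepsilon\le1/2$. Suppose a given polynomial $P$ of degree at most $d$ agrees with some polynomial of degree at most $k$ on at least a fraction $1/p+\varepsilon$ of $\F^n$. A polynomial of degree at most $k$ with agreement at least $1/p+\eta$ can be found deterministically in time $\mathrm{poly}(n/\eta)$. Here $\eta=\varepsilon^{O(1)}$ if $p>d$, and $\eta=\exp(-\log_2^{O(1)}(2/\varepsilon))$ for every $p$.
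\end{theorem}

Proposition~\ref{prop:eth} shows that, in contrast with Theorem~\ref{thm:bias}, the dependence of the time on $\varepsilon$ cannot be removed. Two gaps remain. We do not reach, in polynomial time, the linear length that exists by \cite{CY}. Also, Theorem~\ref{thm:refine}(b) and the polynomial bounds of Theorem~\ref{thm:decode} are proved only for $p>d$.

\subsubsection*{Proof Overview}
We pass from a polynomial to its symmetric $k$-linear form $T$. Choose $t$ vectors for each of the first $k-1$ arguments. This gives $t^{k-1}$ linear functionals in the last argument, and we increase their rank by local search. If they become independent, they certify that $T$ is pseudorandom. If the search gets stuck, a determinant vanishes identically, and differentiating it decomposes $T$. Decompositions were obtained by differentiating an equation in \cite{BDE}, and from points of locally maximal rank in \cite{CM,MZ}. What matters here is that our determinant has polynomial size and that a suitable point can be found greedily.

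To find a smallest refinement, we first express the input through its derivatives in random directions. These lie in a polynomial ring generated by the derivatives of the unknown optimal factor. We then remove superfluous generators one at a time, using derivations that annihilate the input.

In low characteristic a decomposition of $T$ need not give one of the polynomial, as the quartic symmetric polynomial over $\F_2$ shows \cite{GT,LMS}. We show, algorithmically, that the only obstruction is a divided $p$th power. These powers, and the algebra of forms we use, appear in the work of Tao and Ziegler \cite{TZ}. We bound their bias by a rank argument in the style of Smolensky \cite{Smo}.

\subsection{Definitions}\label{sec:defs}
A polynomial is a function on $\F^n$, given by the coefficients of its expression with individual degrees less than $p$. Let $D_hP(x)=P(x+h)-P(x)$. If $\deg P\le k$, then
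\[
\dd^kP(h_1,\dots,h_k)=D_{h_1}\cdots D_{h_k}P
\]
is symmetric and multilinear, and the Gowers norm is given by $\|\eF(P)\|_{U^k}^{2^k}=\bias(\dd^kP)$. Expanding $\eF(\Gamma)$ in characters shows that
\begin{equation}\label{eq:fourier}
\cor_k\bigl(P+\Gamma(Q_1,\dots,Q_r)\bigr)\le p^r\cor_k(P)\qquad\text{whenever all }\deg Q_i<k.
\end{equation}
Together with the monotonicity of the Gowers norms, this gives
\begin{equation}\label{eq:compare}
p^{-\rank_{k-1}(P)}\le\cor_k(P)\le\|\eF(P)\|_{U^k}.
\end{equation}
In particular $\cor_k(P)\ge p^{-n}$ for $k\geq2$.

For a multilinear map $S$ to $\F$, the mean of $\eF(S)$ is the probability that $S(x_1,\dots,x_{k-1},\cdot)=0$. We use two facts from \cite{Lov}. First, $\bias(S+S')\ge\bias(S)\bias(S')$ for multilinear $S,S'$ on the same spaces. Second, composing the arguments of $S$ with linear maps does not decrease its bias.

\begin{definition}
A \emph{factor} is a list of nonconstant polynomials, and its \emph{dimension} is their number. A factor \emph{refines} $\cF$ if every member of $\cF$ is a function of its members. The \emph{level} of a nonzero linear combination is the largest degree of a member that has a nonzero coefficient. A factor is \emph{$s$-regular} if every such combination $R$, of level $k$, has $\rank_{k-1}(R)\ge s$. It is \emph{$s$-uniform} if every such $R$ has $\|\eF(R)\|_{U^k}\le p^{-s}$. For a function $F$ we take $s=F(M)$, where $M$ is the dimension.
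\end{definition}

By \eqref{eq:compare}, uniform factors are regular.

\section{Decomposing a symmetric form}\label{sec:forms}

\subsection{The algebra of forms}
Let $K$ be a field of characteristic $p$. A \emph{form of degree $k$} is a symmetric $k$-linear map $(K^n)^k\to K$ that vanishes whenever $p$ of its arguments coincide. It suffices to check the last condition on basis vectors, since the other multinomial coefficients vanish modulo $p$. Symmetric multilinear maps are multiplied by the rule
\[
(AB)(x_1,\dots,x_{a+b})=\sum_{|I|=a}A(x_I)B(x_{I^c}),\qquad a=\deg A,\quad b=\deg B.
\]
Let $X_1,\dots,X_n$ be the coordinate functionals in any basis. The monomial $X^\alpha$ takes the value $\alpha!$ on tuples of basis vectors with multiplicities $\alpha$, and vanishes on all other such tuples. So the forms make up the graded algebra
\[
\Lambda=K[X_1,\dots,X_n]/(X_1^p,\dots,X_n^p).
\]
Over $\F$, the form $\dd^kP$ is the homogeneous part of $P$ of degree $k$, read in $\Lambda$. Hence writing $\dd^kP$ as a sum of $r$ products of forms of positive degree gives a decomposition of $P$ of length at most $r$.

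A \emph{contraction} of a form is obtained by fixing at least one argument and leaving at least one free. It is again a form. For a family $\cL$ of forms of positive degree, let $\id\cL$ be the ideal it generates in $\Lambda$. Let $[\cL]$ be the set of sums of terms $L(x_I)B(x_{I^c})$, where $L\in\cL$ and $B$ is any multilinear map, not necessarily symmetric. Averaging over permutations of the arguments shows that
\begin{equation}\label{eq:average}
\text{a form of degree }k<p\text{ that lies in }[\cL]\text{ lies in }\id\cL.
\end{equation}
In bounded degree, we can test membership in $\id\cL$ and find the coefficients by solving a linear system of polynomial size.

We sometimes need a field with more than $N$ elements. If $p>N$ we use $\F$. Otherwise we build one of size at most $N^2$ by exhaustive search. Its degree over $\F$ is $\ell\le1+\log_2N$. In a basis $\omega_1=1,\omega_2,\dots,\omega_\ell$ of $K$, each form over $K$ has $\ell$ \emph{components} over $\F$. If a form over $\F$ lies in $[\cL]$ over $K$, then it lies in $[\cL']$ over $\F$, where $\cL'$ lists the components of $\cL$. To see this, take the first component of the identity.

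For a form $A$ of degree $a\ge1$, its \emph{divided power} is
\[
A^{[j]}(x_1,\dots,x_{ja})=\sum_{\{I_1,\dots,I_j\}}A(x_{I_1})\cdots A(x_{I_j}),
\]
summed over partitions of $[ja]$ into sets of size $a$. If $a\ge2$, this is a form. Indeed, suppose $p$ arguments coincide, and let $\mathbb Z/p$ rotate their positions. Orbits of size $p$ contribute zero. A fixed partition has no singletons, so it keeps the $p$ positions in one part, and it also contributes zero. Counting partitions gives the identities
\begin{equation}\label{eq:dp}
\begin{aligned}
(A+B)^{[j]}&=\sum_iA^{[i]}B^{[j-i]},& A^{[i]}A^{[j]}&=\tbinom{i+j}{i}A^{[i+j]},\\
(GH)^{[j]}&=j!\,G^{[j]}H^{[j]},&\qquad (A^{[j]})^{[i]}&=\Bigl(\prod_{b=1}^i\tbinom{bj-1}{j-1}\Bigr)A^{[ij]}.
\end{aligned}
\end{equation}
Here $\deg A=\deg B$, and $G,H$ have positive degree. In particular $(GH)^{[j]}=0$ for $j\ge p$.

\subsection{Free forms}
\begin{definition}
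Let $k\ge2$. A \emph{$t$-frame} is an array of vectors $u_{j,i}\in K^n$ with $j\in[k-1]$ and $i\in[t]$. For $\alpha\in[t]^{k-1}$ put $u_\alpha=(u_{1,\alpha_1},\dots,u_{k-1,\alpha_{k-1}})$. A space $\cT$ of forms of degree $k$ is \emph{$t$-free modulo} a subspace $\cN$, with frame $u$, if
\[
\sum_\alpha T_\alpha(u_\alpha,\cdot)=0\ \text{ with all }T_\alpha\in\cT\qquad\Longrightarrow\qquad\text{all }T_\alpha\in\cN.
\]
A single form $T$ is \emph{$t$-free} if, for some $t$-frame, the functionals $T(u_\alpha,\cdot)$ are linearly independent.
\end{definition}

If $\cT$ is $t$-free modulo $\cN$, then every $T\in\cT\setminus\cN$ is $t$-free.

\begin{lemma}[Local search]\label{lem:search}
Let $\cT$ be an $m$-dimensional space of forms of degree $k\ge2$ over a finite field $K$ with $|K|>mt^{k-1}$. With $(n+m+t)^{O_k(1)}$ field operations one can find a frame $u$, a subspace $\cN$, and a family $\cL$ of at most $m(t+1)^{k-1}$ forms of degree less than $k$, such that $\cT$ is $t$-free modulo $\cN$ with frame $u$, and $\cN\subseteq[\cL]$.
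\end{lemma}

\begin{proof}
Let $T_1,\dots,T_m$ be a basis of $\cT$, and let $M(u)$ be the $n\times mt^{k-1}$ matrix with columns $T_i(u_\alpha,\cdot)$. Fix $\Omega\subseteq K$ of size $mt^{k-1}+1$. A \emph{move} chooses an index $\alpha$, standard basis vectors $v_1,\dots,v_{k-1}$ and $\lambda\in\Omega^{k-1}$, and adds $\lambda_jv_j$ to $u_{j,\alpha_j}$ for each $j$. There are polynomially many moves. Starting from $u=0$, apply moves that increase the rank of $M(u)$ until there are none. Let $\rho$ be the final rank.

Let $\cN$ be spanned by the forms $\sum_iw_{i,\alpha}T_i$, over all $w\in\ker M(u)$ and all $\alpha$. Freeness modulo $\cN$ holds by definition. Let $\cL$ consist of the contractions of the $T_i$ with frame vectors from distinct rows. There are fewer than $m(t+1)^{k-1}$ of them.

Choose a nonsingular $\rho\times\rho$ submatrix of $M(u)$. Adding one more column gives a $\rho\times(\rho+1)$ matrix, whose signed maximal minors form a vector $w\in\ker M(u)$. These vectors span the kernel. So it suffices to fix one such $w$ and one $\alpha$, and to show that $\sum_iw_{i,\alpha}T_i\in[\cL]$.

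For vector variables $x=(x_1,\dots,x_{k-1})$, let $u(x)$ be the frame with $x_j$ added to $u_{j,\alpha_j}$. Let $w(x)$ be the vector of the same signed minors of $M(u(x))$, and put
\[
\Phi(x,z)=\sum_{i,\beta}w_{i,\beta}(x)\,T_i(u(x)_\beta,z).
\]
If $z$ is a standard basis vector, then up to sign $\Phi$ is a minor of $M(u(x))$ of order $\rho+1$, or a determinant with a repeated row. Substitute $x_j=\lambda_jv_j$. The result has degree at most $\rho+1<|\Omega|$ in each $\lambda_j$. It vanishes on $\Omega^{k-1}$, because no move increases the rank. So its coefficient of $\lambda_1\cdots\lambda_{k-1}$ is zero. Thus the part of $\Phi$ that is linear in every $x_j$ vanishes on all tuples of basis vectors, and hence identically.

We now compute that part. By multilinearity,
\[
T_i(u(x)_\beta,z)=\sum_{J\subseteq\{j:\,\beta_j=\alpha_j\}}T_i\bigl(x_J,(u_{j,\beta_j})_{j\notin J},z\bigr).
\]
The set $J=[k-1]$ occurs only for $\beta=\alpha$, and these terms contribute $\sum_iw_{i,\alpha}T_i(x,z)$. Every other term contributes a member of $\cL$ evaluated at $(x_J,z)$, times a multilinear function of $(x_j)_{j\notin J}$. The total is zero, so $\sum_iw_{i,\alpha}T_i\in[\cL]$.
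\end{proof}

Apply the lemma over an extension of $\F$, intersect $\cN$ with the original space, and take the components of $\cL$. This gives the following version.

\begin{corollary}\label{cor:search}
Let $\cT$ be a space of forms of degree $k\geq2$ over $\F$, of dimension at most $m$. In time $(n+m+t+\log p)^{O_k(1)}$ one can find a subspace $\cN$ and a family $\cL$ over $\F$ with the following properties, for some $\ell\le1+\log_2(mt^{k-1})$. The family has at most $\ell m(t+1)^{k-1}$ forms, all of degree less than $k$, and $\cN\subseteq[\cL]$. Every $T\in\cT\setminus\cN$ is $t$-free over the extension of degree $\ell$.
\end{corollary}

\subsection{Exact computation from random derivatives}
Bogdanov and Viola \cite{BV} approximate a biased polynomial by a function of a few random derivatives. For forms of low rank there is an exact statement.

\begin{lemma}\label{lem:exact}
Let $T$ be a form of degree $k\ge2$ over $\F$ that is a sum of $r$ products of forms of positive degree. Let $u_1,\dots,u_N$ be independent uniform vectors. Except with probability at most $2kpr/N$, the form $T$ is a polynomial in its contractions with the $u_j$.
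\end{lemma}

\begin{proof}
Assume $T\ne0$. By \eqref{eq:dp}, $T^{[j]}=0$ for $j>(p-1)r$. Let $\nu$ be largest with $T^{[\nu]}\ne0$. Go through the $u_j$ in order, and keep a vector if fixing it as the next argument of $T^{[\nu]}$ leaves a nonzero map. Each vector is kept with probability at least $1/2$. By Markov's inequality, except with probability $2k\nu/N$ we obtain a tuple $w$ of $k\nu$ vectors with $T^{[\nu]}(w)\ne0$.

Expand $0=T^{[\nu+1]}(w,x_1,\dots,x_k)$. The partitions in which the $x_j$ form one part contribute $T^{[\nu]}(w)T(x)$. In every other partition, each part contains a position of $w$. Group these by the induced partition $\{W_1,\dots,W_{\nu+1}\}$ of the positions of $w$. Each group sums to the product $\prod_jT(w_{W_j},\cdot)$ in $\Lambda$, whose factors are contractions or scalars.
\end{proof}

\section{Uniform Refinement}

\subsection{Certifying uniformity}
\begin{lemma}\label{lem:gowers}
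Let $2\le k<p$, and let $T$ be a form of degree $k$ over $\F$ that is $t$-free over an extension $K$ of degree $\ell$. Then $\bias(T)\le p^{-(t-1)/\ell^{k-2}}$.
\end{lemma}

\begin{proof}
Let $\tau:K\to\F$ be a nonzero linear functional, and view $S=\tau\circ T$ as an $\F$-multilinear map on $(K^n)^k$. Write $x_j=\sum_a\omega_ax_{j,a}$ with $x_{j,a}\in\F^n$. Then
\[
S=\sum_{a_1,\dots,a_{k-1}}T\bigl(x_{1,a_1},\dots,x_{k-1,a_{k-1}},\tau(\omega_{a_1}\cdots\omega_{a_{k-1}}x_k)\bigr),
\]
with $\tau$ applied coordinatewise. The two facts from \cite{Lov} give $\bias(S)\ge\bias(T)^{\ell^{k-1}}$.

Now substitute $x_j=\sum_iy_{j,i}u_{j,i}$ for $j<k$, where $y_j\in K^t$. By freeness, $T(x_1,\dots,x_{k-1},\cdot)$ vanishes only if some $y_j$ is zero. Hence $\bias(S)\le(k-1)|K|^{-t}\le p^{-\ell(t-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test} for $k<p$]
Let $t$ be least with $t-1\ge2^ks(1+\log_2(mt^{k-1}))^{k-2}$. Then $t=O_k(s\log^{k-2}(2ms))$. Apply Corollary~\ref{cor:search} to the span of the $\dd^kP_i$. If $\dd^kP_c\in\cN$ for some $c\ne0$, then \eqref{eq:average} gives a decomposition of $P_c$ of length at most $|\cL|$. This is (ii). Otherwise Lemma~\ref{lem:gowers} and \eqref{eq:compare} give (i).
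\end{proof}

The case $p\le k$ is proved in Section~\ref{sec:low}, using only Section~\ref{sec:forms}.

\subsection{Refining a factor}
To \emph{test} a factor of dimension $M$, check that its members of degree one are linearly independent modulo constants. Then, for each $k\ge2$ that occurs, apply Theorem~\ref{thm:test} to the members of degree $k$, with $s=\min(F(M),n+1)$. Outcome (i) is impossible for $s=n+1$. Adding a polynomial of degree less than $k$ changes neither $\cor_k$ nor the $U^k$ norm. So a factor that passes is $F$-regular, and it is $F$-uniform if $p>d$.

\begin{proof}[Proof of Theorem~\ref{thm:refine}(a)]
If the current dimension $M$ exceeds $n$, return the $n$ coordinate functions. Otherwise test the factor, and stop if it passes. If it fails in degree one, delete a dependent member. If it fails in degree $k\ge2$, delete a member with $c_i\ne0$ and add the nonconstant polynomials among $Q_0,A_j,B_j$. Then repeat.

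Let $M_k$ count the members of degree $k$. The vector $(M_d,\dots,M_1)$ decreases lexicographically, so there are at most $(n+1)^d$ rounds. Each round adds at most $(M+F(M))^{O_d(1)}$ members. Lexicographic induction therefore bounds the final dimension in terms of $d$, $m$ and $F$.

Give each member its degree as a weight. A deleted member of degree $k$ is a polynomial of weighted degree at most $k$ in the new factor. So the inputs remain polynomials of degree at most $d$ in the current members, and these expressions can be updated in polynomial time.
\end{proof}

\subsection{Finding a smallest refinement}
In this subsection $p>d$. For vectors $u=(u_1,\dots,u_N)$ and a multi-index $\alpha$, let $\partial^\alpha=\prod_j\partial_{u_j}^{\alpha_j}$, where $\partial_v$ is the formal directional derivative. For a factor $\cR=(R_1,\dots,R_M)$ with degrees $d_i\le d$, let $\cR^u$ list the $\partial^\alpha R_i$ with $0\le|\alpha|<d_i$. The next lemma is a quantitative form of known properties of regular factors; compare \cite{GT,BFL}.

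\begin{lemma}\label{lem:deriv}
Let $\cR$ be $S$-uniform, where $S>0$.
\begin{enumerate}
\item[(a)] For uniformly random $u$, except with probability at most $p^{M(N+1)^d-S/2}$, each member $\partial^\alpha R_i$ of $\cR^u$ has degree $d_i-|\alpha|$, and $\cR^u$ is $2^{-d-1}S$-uniform.
\item[(b)] Suppose $S>M(dM+1)^d$. If $G\ne0$ has individual degrees less than $p$, then $G(\cR)\ne0$, and its degree equals the weighted degree of $G$ with weights $d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\Phi(x,u)=\sum_i\sum_{|\alpha|\le d_i}c_{i,\alpha}\partial^\alpha R_i(x)$ with $c\neq0$, as a polynomial in $x$ and $u$. Let $k$ be the largest $d_i$ that occurs, and fix an $\alpha$ that occurs with it. In $\dd^k\Phi$, restrict $\alpha_j$ arguments to the coordinates of $u_j$, for each $j$, and restrict the others to the coordinates of $x$. The result is $\alpha!\sum_{d_i=k}c_{i,\alpha}\dd^kR_i$. Restriction does not decrease the bias of a multilinear map, so
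\begin{equation}\label{eq:phi}
\bias(\Phi)\le\|\eF(\Phi)\|_{U^k}\le p^{-S}.
\end{equation}

For (a), let $R$ be a nonzero combination of the $\partial^\alpha R_i$ with $d_i-|\alpha|=j$. Then $\E_u\bias(\dd^jR)$ is the bias of a polynomial $\Phi$ as above, with $N+j$ directions. So $\bias(\dd^jR)\le p^{-S/2}$ except with probability $p^{-S/2}$. Take a union bound over the combinations.

For (b), take $N=\sum_id_i$. By \eqref{eq:phi} and Fourier inversion, the vector $(\partial^\alpha R_i(x))_{i,|\alpha|\le d_i}$ takes every value as $x$ and $u$ vary. By Taylor's formula, we can therefore make each $R_i(x+\sum_jy_ju_j)$ a product of $d_i$ of the variables $y_j$, with disjoint sets for distinct $i$. Then $G(\cR)$ restricts to a nonzero reduced polynomial in $y$ whose degree is the weighted degree of $G$. This bounds $\deg G(\cR)$ from below, and the upper bound is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refine}(b)]
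For each guess $M\le n$ we build a candidate in two phases. We return the smallest among the candidates that pass the test and the output of part (a). That output has dimension at most $n$, so larger guesses are not needed. Put
\[
L_d=(M+1)^d,\qquad N_k=20d^2pL_k^2,\qquad L_{k-1}=L_k(N_k+1)^d.
\]
All these numbers are polynomial in $M$.

\emph{First phase.} Let $\cP_d$ be the span of $\cF$, and let $\cQ$ be empty. At stage $k=d,\dots,2$ we have a space $\cP_k$ of polynomials of degree at most $k$, and we do the following.
\begin{enumerate}
\item Draw $N_k$ new random vectors. Let $\cE$ list the derivatives $\partial^\alpha P$ along them, for $P$ in a basis of $\cP_k$ and $1\le|\alpha|<k$. Give $\partial^\alpha P$ the weight $k-|\alpha|$.
\item Let $\cW$ be spanned by the products of members of $\cE$ of total weight $k$. Compute the subspace $\cN_k$ of those $P\in\cP_k$ with $\deg(P-W)<k$ for some $W\in\cW$.
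\item Add to $\cQ$ a basis of a complement of $\cN_k$ in $\cP_k$.
\item Let $\cP_{k-1}$ be spanned by $\cE$ and by one such difference $P-W$ for each $P$ in a basis of $\cN_k$.
\end{enumerate}
Finally add to $\cQ$ a basis of $\cP_1$ modulo constants. Let $Y_i$ be a variable for $Q_i\in\cQ$, of weight $\deg Q_i$. Solve a linear system for a tuple $\Gamma$ of polynomials in $\F[Y]$, of weighted degree at most $d$, with $\cF=\Gamma(\cQ)$. If there is none, abandon this guess.

\emph{Second phase.} Call a derivation $\Delta$ of $\F[Y]$ \emph{cancelling} if $\Delta\Gamma=0$ and, for some $j\ge1$, it lowers weighted degrees by at least $j$ and has $\Delta Y_i=1$ for a variable $Y_i$ of weight $j$. For each $i$ these conditions are a linear system in the coefficients of the $\Delta Y_l$. Given such a derivation, use the usual slice construction:
\[
Y_l'=\sum_{a=0}^d\frac{(-Y_i)^a\,\Delta^aY_l}{a!}\qquad(l\ne i).
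\]
Telescoping gives $\Delta Y_l'=0$. The change of variables to $(Y_i,Y')$ is triangular and preserves weighted degrees, and in the new variables $\Delta=\partial/\partial Y_i$. Since $d<p$, the tuple $\Gamma$ does not involve $Y_i$ in these variables. Replace $\cQ$ by the shorter list $Y'(\cQ)$, and repeat until there is no cancelling derivation. The final list, without any constants, is the candidate. Both phases take polynomial time.

\emph{Analysis.} Let $\cR$ be an $F^*$-regular refinement of degree at most $d$ and dimension $M\le n$. Put $S=(M+F(M))^{C'}$ for a large constant $C'$. If $C$ is large enough, outcome (ii) of Theorem~\ref{thm:test} with $s=S$ cannot occur for $\cR$. So $\cR$ is $S$-uniform. By Lemma~\ref{lem:deriv}(b), the inputs are polynomials in $\cR$ of weighted degree at most $d$. Hence $\dim\cP_d\le L_d$, and then $\dim\cP_k\le L_k$ for all $k$.

Let $u$ list all the random vectors, so that $|\cR^u|\le L_1$. With probability at least $2/3$, both of the following hold.
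\begin{enumerate}
\item[(E1)] The conclusion of Lemma~\ref{lem:deriv}(a) holds for $\cR^u$.
\item[(E2)] For each $k\ge2$, every $P\in\cP_k$ such that $\dd^kP$ is a sum of at most $L_k$ products of forms of positive degree lies in $\cN_k$.
\end{enumerate}
Indeed, (E1) fails with probability at most $1/10$ if $C'$ is large. For (E2), condition on the earlier stages and choose a maximal independent set among the forms in question. Lemma~\ref{lem:exact}, applied to each of them, bounds the failure probability at stage $k$ by $L_k\cdot2kpL_k/N_k\le1/(10d)$.

Assume (E1) and (E2). Let $\cB$ be the polynomial ring with one variable for each member of $\cR^u$, weighted by its degree. By Lemma~\ref{lem:deriv}(b) for $\cR^u$, we may identify its elements of weighted degree at most $d$ with functions on $\F^n$, and the two notions of degree agree. By the chain rule and induction, $\cP_k\subseteq\cB$. Moreover $\cP_k$ involves only the variables that use vectors drawn before stage $k$, and there are at most $L_k$ of these.

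For $P\in\cB$ of degree at most $k$, call the terms that are multiples of variables of weight $k$ its \emph{leading linear part}. Suppose this part vanishes for some $P\in\cP_k$ with $k\ge2$. Grouping monomials by their first variable writes $\dd^kP$ as a sum of at most $L_k$ products, so $P\in\cN_k$. Therefore the members of $\cQ$ of each degree have independent leading linear parts. For degree one this holds by construction.

Complete these linear parts to bases by adding a set $Z$ of variables. The change of variables to $(\cQ,Z)$ is then block triangular, so $(\cQ,Z)$ generates $\cB$ freely and gives the same weighted degrees. Upward induction on $k$ shows that $\cP_k\subseteq\F[\cQ]$. So $\Gamma$ exists. The second phase preserves the independence of the leading linear parts, so the final $\cQ$ also has such a completion $Z$.

Suppose the final $\cQ$ had more members of some degree $j$ than $\cR$ does. Then the leading linear part of one of them, $Q_i$, would involve a variable $y\in\cR^u\setminus\cR$ of weight $j$. The derivation $\partial/\partial y$ of $\cB$ annihilates $\cF$, lowers degrees by at least $j$, and sends $Q_i$ to a nonzero constant. Follow it by the homomorphism that fixes $\cQ$ and sends $Z$ to zero. After scaling, this is a cancelling derivation of $\F[\cQ]$, a contradiction. Hence $|\cQ|\le M$.

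Finally, a nonzero combination of $\cQ$ of level $k$ differs from its nonzero leading linear part by a function of at most $L_1$ polynomials of degree less than $k$. Its rank is therefore at least $2^{-d-1}S-L_1$. For large $C'$ this excludes outcome (ii), so the candidate passes the test.
\end{proof}

\section{Applications}

\subsection{Computing a biased polynomial}
\begin{proof}[Proof of Theorem~\ref{thm:bias}]
Run Theorem~\ref{thm:test} on $P$ with $m=1$ and parameter $s'=1,2,\dots$ until it returns a decomposition. At that point $\cor_d(P)\le p^{-(s'-1)}$. So $s'\le s\le n+1$.
\end{proof}

The reduction of \cite{KL} follows, and the algorithm does not need to be given the approximation.

\begin{corollary}[Worst-case to average-case reduction]
Let $\deg P=d\geq2$. Suppose that $\bias(P-\Gamma(P_1,\dots,P_m))\ge\delta$ for some function $\Gamma$ and some $P_i$ of degree less than $d$. From $P$ alone one can find, deterministically and in time $(n+\log p)^{O_d(1)}$, a decomposition of length $(2+m+\log_p(1/\delta))^{O_d(1)}$.
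\end{corollary}

\begin{proof}
By \eqref{eq:fourier}, $\cor_d(P)\ge\delta p^{-m}$.
\end{proof}

\subsection{Decoding from polynomial noise}
Here $p$ and $d$ are fixed. We use Viola's generator \cite{Vio}: in time $\mathrm{poly}(N/\zeta)$ one can construct a multiset $H\subseteq\F^N$ such that the means of $\eF(R)$ over $H$ and over $\F^N$ differ by at most $\zeta$, for every $R$ of degree at most $d$.

The next lemma writes a phase as a multiple of an average of phases of lower degree. It is in the spirit of \cite{BV}, and of an approximation for multilinear forms due to Mili\'cevi\'c and Randjelovi\'c (see \cite{MM}).

\begin{lemma}\label{lem:lower}
Given $P$ of degree $j$ with $2\le j\le d$, one can compute in polynomial time a polynomial $P_h(x)$ of degree at most $j$ in $(x,h)\in\F^n\times\F^N$, and of degree less than $j$ in $x$, such that
\begin{equation}\label{eq:lower}
\E_h\eF(P_h(x))=\beta\,\eF(P(x))\qquad\text{for all }x.
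\end{equation}
Here $\beta\ge\cor_j(P)^{2^j}$ if $p>d$. In general $\beta=p^{-r}$, with $r$ the length in Theorem~\ref{thm:bias}.
\end{lemma}

\begin{proof}
If $p>d$, take $P_h(x)=P(x)-\dd^jP(x+h_1,\dots,x+h_j)/j!$, so that $\beta=\bias(\dd^jP)$. In general, take a decomposition and put $P_h=P-\sum_i(A_i+h_i)(B_i+h_i')$. In both cases a translation of $h$ removes $x$ from the subtracted term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
Choose an increasing function $\lambda(\delta)\le\delta$ such that $\beta\delta\ge2\lambda(\delta)$ whenever $\cor_j(P)\ge\delta$ in Lemma~\ref{lem:lower}. For $p>d$ take $\lambda(\delta)=\delta^{2^d+1}/2$. In general take $\lambda(\delta)=\exp(-\log_2^C(4/\delta))$ with $C$ large.

We claim the following for $0\le j\le k$. Given $P$ of degree at most $d$ and $\delta\le\cor_{j+1}(P)$, we can compute in time $\mathrm{poly}(n/\delta^*)$ a list of polynomials of degree at most $j$ that contains some $Q'$ with $\bias(P-Q')\ge\delta^*$. Here $\delta^*$ results from a bounded number of applications of $\lambda$ to $\delta$. For $j=0$ the list is $\{0\}$.

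Let $j\ge1$, and fix $Q$ with $\deg Q\le j$ and $\bias(P-Q)\ge\delta$. If $\deg P>j$, then \eqref{eq:lower} gives
\[
\Bigl|\E_{x,h}\eF(P_h(x)-Q(x))\Bigr|\ge2\lambda(\delta).
\]
Apply the generator with $\zeta=\lambda(\delta)$, for each fixed $x$. It follows that some $h\in H$ has $\bias(P_h-Q)\ge\lambda(\delta)$. List the $P_h$ with $h\in H$, and repeat on those whose degree still exceeds $j$. After at most $d$ rounds we have a list of polynomials of degree at most $j$. It contains some $Q_1$ with $\bias(Q-Q_1)\ge\delta_1$, where $\delta_1$ is the $d$th iterate of $\lambda$ at $\delta$.

Put $R=Q-Q_1$, so that $\bias((P-Q_1)-R)\ge\delta$. We show that $\cor_j(P-Q_1)\ge\lambda(\delta_1)$. This is clear if $\deg R<j$. Otherwise $j\ge2$, because $R$ is biased. Then \eqref{eq:lower}, applied to $R$, gives some $R_h$ of degree less than $j$ with $\bias(P-Q_1-R_h)\ge\lambda(\delta_1)$. Now apply the case $j-1$ to $P-Q_1$ for every $Q_1$ in the list, and add $Q_1$ to the results. This proves the claim.

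The agreement of $P$ and $Q$ is $\frac1p\sum_{c\in\F}\E\eF(c(P-Q))$. So the hypothesis gives $\cor_{k+1}(cP)\ge\varepsilon$ for some $c\ne0$. Apply the claim to every $cP$, divide the results by $c$, and add all constants. A function of bias at least $\delta^*$ takes some value with probability at least $1/p+\delta^*/(2p)$. Hence some candidate has that much agreement with $P$. Use the generator to estimate each agreement within $\delta^*/(8p)$, and return the best candidate. This gives $\eta=\delta^*/(4p)$.
\end{proof}

\begin{proposition}\label{prop:eth}
Assume the Exponential Time Hypothesis, and fix $p$ and $C$. There is $c_0>0$ such that the problem of Theorem~\ref{thm:decode}, with $k=1$, $d=6$ and $\eta=\exp(-\log_2^C(2/\varepsilon))$, cannot be solved deterministically in time $n^{O(1)}\varepsilon^{-c_0}$.
\end{proposition}

\begin{proof}
By sparsification \cite{IPZ} and the usual encoding of clauses, deciding a system of $t$ quadratic equations $f(a)=0$ in $t$ unknowns over $\F$ takes time $2^{\Omega(t)}$. Let $A_1,\dots,A_t,B_1,\dots,B_t$ be copies of $\sum_{j\le N}x_jx_j'$ on disjoint variables. With new variables $y_1,\dots,y_t$, put $P=B\cdot f(A)+A\cdot y$.

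A nonzero combination of the $A_i$ and $B_i$, plus any affine function, has bias at most $p^{-N}$. Split according to the value of $(A,B)$ and expand the indicators in characters. For affine $Q$ and $c\ne0$ this gives
\[
\Bigl|\E\eF(c(P-Q))-p^{-t}\sum_{a:\,f(a)=0}\E\eF(c(a\cdot y-Q))\Bigr|\le p^{2t-N}.
\]
Let $\varepsilon=p^{-t}/4$, and choose $N=t^{O(1)}$ with $p^{2t-N}<\min(\varepsilon,\eta)$. If $f(a)=0$, then $Q=a\cdot y$ has agreement at least $1/p+\varepsilon$ with $P$. Conversely, if $Q$ has agreement at least $1/p+\eta$, then some term of the sum is nonzero. So the linear part of $Q$ is $a\cdot y$ for a solution $a$. A decoder therefore solves the system.
\end{proof}

\section{Low Characteristics}\label{sec:low}

It remains to prove Theorem~\ref{thm:test} for $p\le k$. We need substitutes for \eqref{eq:average} and for Lemma~\ref{lem:gowers}. Both come from tuples of vectors on which given forms take prescribed values. A \emph{subtuple} always uses distinct positions.

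\subsection{Orthogonal blocks}
\begin{lemma}\label{lem:blocks}
Let $\cT$ be an $m$-dimensional space of forms of degree $a\ge2$ that is $t$-free modulo $\cN$, with a given frame. Let $A_1,\dots,A_g$ be a basis of a complement of $\cN$. Let $\cL$ be a family of at most $N$ forms of positive degree less than $a$. If $t\ge(h+m+N)^{c_a}$ for a suitable constant $c_a$, one can find in polynomial time $a$-tuples $w_{b,i}$, for $b\in[h]$ and $i\in[g]$, called \emph{blocks}, with the following properties.
\begin{enumerate}
\item[(1)] $A_j(w_{b,i})=\delta_{ij}$, and $T(w_{b,i})=0$ for all $T\in\cN$.
\item[(2)] In each concatenation $(w_{1,i_1},\dots,w_{h,i_h})$, the forms of $\cL$ vanish on all subtuples, and the forms of $\cT$ vanish on all subtuples other than the $h$ blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $h=1$. Put $t'=2^a(N+1)$, and suppose $t\ge t'^{\,a}$. We choose a $t'$-frame $u'$ row by row. Its $j$th row consists of combinations of the $j$th row of $u$, with linearly independent coefficient vectors. We require each $L\in\cL$ to vanish on all tuples of vectors from distinct rows of $u'$. Given the earlier rows, this imposes at most $N2^{a-1}t'^{\,a-2}<t'^{\,a-1}$ linear conditions on each new vector, so the choice is possible. A Kronecker product of matrices of full row rank has full row rank. Hence $\cT$ is still free modulo $\cN$ with frame $u'$.

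Let $U_0$ be spanned by the functionals $T(u'_\beta,\cdot)$ with $T\in\cN$. Let $U_1$ be spanned by the functionals obtained from members of $\cL$ by fixing all arguments but one at vectors from distinct rows of $u'$. The same count gives $\dim U_1<t'^{\,a-1}$.

By freeness, the $gt'^{\,a-1}$ functionals $A_j(u'_\beta,\cdot)$ are independent modulo $U_0$. So for some $\beta$ the span of $A_1(u'_\beta,\cdot),\dots,A_g(u'_\beta,\cdot)$ meets $U_0+U_1$ trivially. Choose vectors $z_i$ annihilated by $U_0+U_1$ with $A_j(u'_\beta,z_i)=\delta_{ij}$. The blocks are $(u'_\beta,z_i)$.

For general $h$, repeat this construction $h$ times. In each round, enlarge $\cL$ by all contractions of $\cL$ and of a basis of $\cT$ with vectors found in earlier rounds. The enlarged family has at most $(N+m)(h(a+m)+1)^{a-1}$ members. To check (2) on a subtuple, consider the last round it meets and fix the arguments from earlier rounds. What remains is a combination of members of the enlarged family of that round.
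\end{proof}

\subsection{From multilinear decompositions to polynomial ones}
We record three consequences of \eqref{eq:dp}. They apply to divided powers of forms of degree at least two.
\begin{enumerate}
\item[(D1)] If $j$ is a power of $p$, then $(A^{[j]})^{[i]}=A^{[ij]}$. Otherwise $A^{[j]}\in\id{A^{[i]}}$ for some $0<i<j$. Both follow from Lucas's theorem.
\item[(D2)] If $A\equiv B\bmod\id\cG$ and all members of $\cG$ have degree less than $\deg A$, then $A^{[j]}\equiv B^{[j]}\bmod\id\cG$. This holds because $(GH)^{[i]}$ is $(GH)^i/i!$ for $i<p$, and is zero for $i\ge p$.
\item[(D3)] $(\sum_\nu c_\nu C_\nu)^{[p]}\equiv\sum_\nu c_\nu^pC_\nu^{[p]}$ modulo the ideal generated by the $C_\nu$.
\end{enumerate}

\begin{lemma}[Symmetrization]\label{lem:sym}
Let $T$ be a form of degree $k\ge2$ over $\F$. Suppose $T\in[\cL]$, for a given family $\cL$ of $N$ forms of degree less than $k$. In polynomial time one can find a family $\cG$ of $(N+2)^{O_k(1)}$ forms over $\F$, of positive degree less than $k$, with the following property. If $p\mid k$ and $k\ge2p$, then $T\equiv C^{[p]}\bmod\id\cG$ for a form $C$ over $\F$ of degree $k/p$, which is also found. Otherwise $T\in\id\cG$.
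\end{lemma}

\begin{proof}
We call Lemma~\ref{lem:search} boundedly many times, with parameters of size $(N+2)^{O_k(1)}$. Work over an extension $K$ that is large enough for all these calls. Call a form \emph{elementary} if it equals $A^{[j]}B$ for forms $A,B$ with $2\le\deg A<k$ and $j\ge1$. We subtract elementary forms from $T$ in order to lower the degrees in $\cL$.

\emph{One round.} Let $\cA$ be a space of forms of degree $a$, where $2\le a<k$. Let $[\cA]^h$ consist of sums of terms that have $h$ factors from $\cA$ on disjoint sets of arguments, times a multilinear map in the other arguments. Suppose a form $S$ of degree $k$ lies in $[\cA]^h+[\cL]$, where now all degrees in $\cL$ are less than $a$, and $1\le h\le k/a$. We find a sum $S_0$ of at most $(\dim\cA)^h$ elementary forms, and a family $\cL'$ of polynomial size with degrees less than $a$, such that
\begin{equation}\label{eq:round}
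S-S_0\in[\cA]^{h+1}+[\cL'].
\end{equation}

Apply Lemmas~\ref{lem:search} and~\ref{lem:blocks} to $\cA$, obtaining $\cN$, forms $A_1,\dots,A_g$ and blocks $w_{b,i}$. Let $\cL'$ consist of $\cL$, the family from Lemma~\ref{lem:search}, and all contractions of $\cL$ and of a basis of $\cA$ with vectors of the blocks. We can write
\[
S=\sum_\pi A_{i_1}(x_{I_1})\cdots A_{i_h}(x_{I_h})\,B_\pi+S_1+S_2.
\]
Here $\pi=\{(I_1,i_1),\dots,(I_h,i_h)\}$ ranges over sets of $h$ disjoint $a$-subsets of $[k]$ with labels in $[g]$, and $B_\pi$ is multilinear in the other arguments. Each term of $S_1$ has $h$ factors from $\cA$, at least one of them in $\cN$. Finally $S_2\in[\cL]$.

Fix $\pi$, list it so that $i_1\le\dots\le i_h$, and substitute $w_{b,i_b}$ for $x_{I_b}$. Let $\kappa$ record the multiplicities of the labels. By symmetry, the left side becomes the form
\[
S_\kappa=S(w_{1,i_1},\dots,w_{h,i_h},\cdot),
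\]
which depends only on $\kappa$. On the right, a term lies in $[\cA]+[\cL']$ if one of its designated factors from $\cA$ or $\cL$ still has a free argument. By Lemma~\ref{lem:blocks}, all other terms vanish, except for the term of $\pi$, which becomes $B_\pi$. Thus $B_\pi\equiv S_\kappa$ modulo $[\cA]+[\cL']$, with equality if no arguments are left.

Replace every $B_\pi$ by the corresponding $S_\kappa$, and note that $S_1,S_2\in[\cL']$. This proves \eqref{eq:round} with
\[
S_0=\sum_{|\kappa|=h}A_1^{[\kappa_1]}\cdots A_g^{[\kappa_g]}S_\kappa.
\]
Computing $S_0$ does not require knowing the $B_\pi$.

\emph{All rounds.} For $a=k-1,\dots,2$, let $\cA$ be spanned by the current generators of degree $a$, and run the rounds $h=1,\dots,\lfloor k/a\rfloor$. This removes those generators, because $[\cA]^h$ is zero in degree $k$ when $ha>k$. At the end the remainder lies in $[\cL]$ for a family $\cL$ of linear forms. It vanishes on their common kernel, so in suitable coordinates each of its monomials lies in $\id\cL$. Start $\cG$ with these linear forms.

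Consider each elementary form $A^{[j]}B$ that was subtracted. If $\deg B>0$, add $A^{[j]}$ to $\cG$. Otherwise $B$ is a scalar and $j\ge2$. If $j$ is not a power of $p$, add the form $A^{[i]}$ given by (D1). In the remaining case $A^{[j]}=(A^{[j/p]})^{[p]}$, which requires $p\mid k$ and $k\ge2p$. We obtain $T\equiv\sum_\nu c_\nu C_\nu^{[p]}\bmod\id\cG$ over $K$.

\emph{Descent.} Replace $\cG$ by its components, and add the components of the $C_\nu$. By (D3), we may then assume that the $C_\nu$ are defined over $\F$ and belong to $\cG$. Taking the first component of the congruence, we may also assume that $c_\nu\in\F$. Since $c_\nu^p=c_\nu$, (D3) gives the result with $C=\sum_\nu c_\nu C_\nu$.
\end{proof}

\subsection{The bias of a divided power}
\begin{lemma}\label{lem:dpbias}
Let $q\ge1$ be a power of $p$, let $a\ge2$, and suppose $k=qa\ge p$. Let $C$ be a form of degree $a$ over $\F$ that is $t$-free over an extension $K$, where $t\ge(s+1)^{c'_k}$ for a suitable constant $c'_k$. If $\deg P\le k$ and $\dd^kP=C^{[q]}$, then $\cor_k(P)\le p^{-s}$.
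\end{lemma}

\begin{proof}
The hypothesis is unaffected by terms of lower degree, so it suffices to bound $\bias(P)$. Put $T=C^{[q]}$. For a nonzero finite-dimensional $\Lambda$-module $\cM$, let $\rho(\cM)$ be the rank of $T^{p-1}$ on $\cM$, divided by $\dim\cM$. Field extensions do not change this number.

\emph{Step 1: $\Pr[P=c]\ge\rho(\Lambda)$ for every $c\in\F$.} Multiplication by $1-(P-c)^{p-1}$ on the functions $\F^n\to\F$ has rank $|P^{-1}(c)|$. Filter these functions by degree. The associated graded algebra is $\Lambda$. The operator raises degrees by at most $k(p-1)$ and induces multiplication by $-T^{p-1}$. Functions with independent leading terms are independent, so the induced map has no larger rank.

\emph{Step 2: $\rho(\Lambda)\ge\rho(\cM)$ for every $\cM$.} Work over the algebraic closure. For a scalar $\lambda$, let $X_i$ act on $\Lambda\otimes\cM$ as $\lambda X_i\otimes1+1\otimes X_i$. These operators commute and have zero $p$th power, so they define a module. For $\lambda=0$ it is a direct sum of copies of $\cM$. For $\lambda\ne0$, induction on the degree in the first factor shows that $1\otimes\cM$ generates it, and counting dimensions shows that it is free. The rank of a matrix at a generic $\lambda$ is at least its rank at $\lambda=0$, which proves the inequality.

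\emph{Step 3: a module with $\rho$ close to $1/p$.} Put $v=\lceil2^{pk}s\ln p\rceil$ and $h=(pq-1)v$. Lemma~\ref{lem:blocks}, applied to the span of $C$, gives a concatenation $w$ of $h$ blocks. Let $\cM=K[\xi_1,\dots,\xi_{ha}]/(\xi_1^2,\dots,\xi_{ha}^2)$. The map
\[
A\longmapsto\sum_{|J|=\deg A}A(w_J)\prod_{j\in J}\xi_j
\]
is a ring homomorphism $\Lambda\to\cM$. It sends $C^{[j]}$ to the elementary symmetric polynomial $\sigma_j(\mu_1,\dots,\mu_h)$, where $\mu_b$ is the product of the variables of block $b$.

Let $\cD$ be the algebra with basis $g_0,\dots,g_{pq-1}$ and product $g_ig_j=\binom{i+j}ig_{i+j}$. The coefficient vanishes modulo $p$ when $i+j\ge pq$. Letting $g_j$ act as $\sigma_j$ makes $\cM$ a $\cD$-module, on which $T$ acts as $g_q$. By Lucas's theorem, $g_q^{p-1}g_i=(p-1)!\,g_{i+q(p-1)}$ for $i<q$. So on a free $\cD$-module, the rank of $g_q^{p-1}$ is at least $1/p$ times the dimension.

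Split the blocks into $v$ groups of size $pq-1$. Then $\cM=\cM_1\otimes\dots\otimes\cM_v$, and $g_j$ acts on a tensor product as $\sum_ig_i\otimes g_{j-i}$. Each $\cM_b$ has dimension at most $2^{pk}$. Its element $1$ generates a submodule $\cD_b\cong\cD$, since $\sigma_0,\dots,\sigma_{pq-1}$ are nonzero and have distinct degrees. Hence $\cM$ has a filtration whose quotients are
\[
(\cM_1/\cD_1)\otimes\dots\otimes(\cM_{b-1}/\cD_{b-1})\otimes\cD_b\otimes\cM_{b+1}\otimes\dots\otimes\cM_v\qquad(b\in[v])
\]
and $\bigotimes_b(\cM_b/\cD_b)$. As in Step~2, a module $\cD\otimes\cM'$ is generated by $1\otimes\cM'$ and is therefore free. So all quotients but the last are free. The last has at most a fraction $\theta=(1-2^{-pk})^v\le p^{-s}$ of the dimension.

The rank of an operator is at least the sum of its ranks on the quotients of a filtration. Thus $\rho(\cM)\ge(1-\theta)/p$. By Steps 1 and 2, every value of $P$ has probability at least $(1-\theta)/p$, and so $\bias(P)\le\theta$.
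\end{proof}

\subsection{Certifying regularity}
\begin{proof}[Proof of Theorem~\ref{thm:test} for $p\le k$]
We maintain a power $q$ of $p$ such that $a=k/q$ is an integer at least two, a subspace $W\subseteq\F^m$, a linear map $c\mapsto C_c$ from $W$ to forms of degree $a$, and a family $\cG$ of forms of positive degree less than $k$. They satisfy
\[
\dd^kP_c\equiv C_c^{[q]}\bmod\id\cG\quad(c\in W),\qquad\qquad\cor_k(P_c)\le p^{-s}\quad(c\notin W).
\]
Initially $q=1$, $W=\F^m$, $C_c=\dd^kP_c$ and $\cG=\emptyset$.

In each stage, apply Corollary~\ref{cor:search} to $\{C_c:c\in W\}$, with the value of $t$ that Lemma~\ref{lem:dpbias} requires for the parameter $s+2|\cG|$. Put $W'=\{c\in W:C_c\in\cN\}$. For $c\in W\setminus W'$, the form $C_c$ is $t$-free. Also $P_c$ differs from a polynomial $P'$ with $\dd^kP'=C_c^{[q]}$ by a function of $2|\cG|$ polynomials of degree less than $k$. Lemma~\ref{lem:dpbias} and \eqref{eq:fourier} give $\cor_k(P_c)\le p^{-s}$. So if $W'=0$, we report (i).

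Otherwise apply Lemma~\ref{lem:sym} to $C_c$ for each $c$ in a basis of $W'$. Let $\cG'$ be the union of the resulting families, whose degrees are less than $a$. If $p\nmid a$ or $a<2p$, then $C_c\in\id{\cG'}$ for any basis vector $c$. By (D2), $\dd^kP_c\in\id{\cG\cup\cG'}$. Solving a linear system then gives (ii).

In the remaining case we have $C_c\equiv(C'_c)^{[p]}\bmod\id{\cG'}$ on the basis. Add these forms $C'_c$ to $\cG'$, and extend $c\mapsto C'_c$ linearly. By (D3) the congruence holds on all of $W'$. By (D2) and (D1),
\[
\dd^kP_c\equiv\bigl((C'_c)^{[p]}\bigr)^{[q]}=(C'_c)^{[pq]}\bmod\id{\cG\cup\cG'}\qquad(c\in W').
\]
We continue with $pq$, $W'$, $C'$ and $\cG\cup\cG'$.

There are at most $\log_2k$ stages, and each replaces $|\cG|$ by at most $(m+s+|\cG|)^{O_k(1)}$. So the length of the decomposition and the running time are as claimed.
\end{proof}

\end{document}
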